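# Hodge integrals on admissible covers for all complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cavalieri evaluated a family of Hodge integrals on spaces of degree $d$ admissible covers of $\mathbb P^1$ as a ratio of sines. We extend his formula from the symmetric group to every finite complex reflection group $W$, with arbitrary monodromy at infinity. The answer is a sum of inverse Schur elements of the Hecke algebra of $W$. We also obtain a Mariño–Vafa formula for $W$, a product formula for Coxeter elements, and a formula for base curves of any genus. The proof constructs the canonical trace of the Hecke algebra uniformly, from a differential equation with an irregular singularity.

## 1. Introduction

### 1.1 Previous results

Cavalieri [C1] considered genus $g$, degree $d$ admissible covers of a parametrized $\mathbb P^1$, with one totally ramified point and $2g+d-1$ simple branch points. He defined

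$$\mathcal I_d(x)=\sum_{g\ge0}\frac{x^{2g+d-1}}{(2g+d-1)!}\int \mathrm{ev}_1^*(\infty)\,c_{2g+d-1}\big(R^1\pi_*f^*(\mathcal O\oplus\mathcal O(-1))\big).$$

He proved for $d=2,3$, and conjectured for all $d$, that

$$\mathcal I_d(x)=\frac{(-1)^{d-1}}{d}\,\frac{(2\sin(x/2))^d}{2\sin(dx/2)}.\tag{1}$$

The strongest later results that I know are the following.

* Cavalieri [C2] proved (1) for all $d$ and extended it to every ramification profile at $\infty$. In parallel with Bryan–Pandharipande [BP], he also solved the theory over every base curve for the antidiagonal torus action.
* The Mariño–Vafa formula [LLZ, OP] evaluates related cubic Hodge integrals on moduli spaces of curves. Ross–Zong [RZ] extended it to cubic $\mathbb Z_r$-Hodge integrals, which are indexed by conjugacy classes of $\mathbb Z_r\wr\mathfrak S_d$.
* For other nonabelian groups, different Hodge integrals have been evaluated for the tetrahedral group [BG] and the binary dihedral groups (Hu; see [BrM]). Grothendieck–Riemann–Roch gives general algorithms, for example [LMN].

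The first two items rely on symmetric functions, so they concern symmetric groups and their cyclic wreath products. We treat all finite reflection groups by a single argument.

### 1.2 The integrals

Let $V$ be a Hermitian vector space of dimension $n$. Let $W\subset U(V)$ be a finite group generated by its set $\mathcal R$ of complex reflections. For $g\in W$, let $Z_g$ be its centralizer. Write its eigenvalues as $e^{2\pi i a_j(g)}$ with $0\le a_j(g)<1$, and put

$$\operatorname{age}(g)=\sum_j a_j(g),\qquad \varepsilon(g)=e^{\pi i\operatorname{age}(g^{-1})},\qquad P_g(\tau)=\prod_{a_j(g)\ne0}(\tau-a_j(g)).$$

Take variables $x_s$ for $s\in\mathcal R$, depending only on the conjugacy class of $s$. Set $x_g=0$ for $g\notin\mathcal R$, and put

$$c_s=e^{\pi i\operatorname{age}(s)}x_s,\qquad D=\sum_{s\in\mathcal R}c_s\,s.$$

The element $D$ is central. It acts on the irreducible representation with character $\chi$ by a scalar $D_\chi$.

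We view admissible $W$-covers, possibly disconnected, as $W$-torsors over balanced twisted curves $\mathcal C$ [ACV]. A point has monodromy $g$ if the isotropy generator acting on its tangent line by $e^{2\pi i/r}$ maps to $g$; here $r$ is the order of the isotropy group. Let $\mathcal V$ be the bundle on $\mathcal C$ associated with $V$. For a marking $p$, let $\mathcal V(-p)$ be the kernel of restriction to the gerbe $p$. Put

$$\mathbb E_p(V)=H^1(\mathcal C,\mathcal V(-p)).$$

This is a vector bundle on the moduli space, because $H^0$ vanishes. We write $\mathrm{eu}_a$ for the Euler class after tensoring with a character of weight $a$.

Let $\mathbf C=(C_1,\dots,C_m)$ be a sequence of conjugacy classes of reflections, and put $x^{\mathbf C}=\prod x_{C_i}$. We use two moduli stacks.

* $\overline M(w,\mathbf C)$ parametrizes covers of genus zero curves with markings $p_0,\dots,p_m$ of monodromy classes $[w],C_1,\dots,C_m$.
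* $\overline A(w,\mathbf C)$ is the parametrized version, with a degree one map $f:\mathcal C\to\mathbb P^1$ such that $f(p_0)=\infty$.

They are smooth and proper, of dimensions $m-2$ and $m$. Define

$$I_w=\sum_{m\ge0,\ \mathbf C}\frac{x^{\mathbf C}}{m!}\int_{\overline A(w,\mathbf C)}c_m\Big(\mathbb E_{p_0}(V)\oplus H^1\big(\mathcal C,\mathcal V^*\otimes f^*\mathcal O(-1)\big)\Big),$$

$$K_w(\tau)=\frac{\delta_{w,1}+x_{w^{-1}}}{|Z_w|}+\sum_{m\ge2,\ \mathbf C}\frac{x^{\mathbf C}}{m!}\int_{\overline M(w,\mathbf C)}\frac{\mathrm{eu}_{-\tau}(\mathbb E_{p_0}(V))\ \mathrm{eu}_{\tau-1}(\mathbb E_{p_0}(V^*))}{1-\psi_{p_0}}.$$

All $\psi$ classes come from the coarse base curve.

Let $W=\mathfrak S_d$ act on its reflection representation, and let $w$ be a $d$-cycle. Then $I_w=\mathcal I_d$, because the structure sheaf of the degree $d$ cover pushes forward to $\mathcal O\oplus\mathcal V$.

### 1.3 Schur elements

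Let $V^{\rm reg}$ be the complement of the reflecting hyperplanes. The group $W$ acts freely on it. Put $B=\pi_1(V^{\rm reg}/W)$.

We represent a braid by a path $\gamma$ from a base point $v$ to some $gv$. The product $\gamma\gamma'$ is $\gamma$ followed by $g\gamma'$. The full twist $\boldsymbol\pi$ is the central element given by $e^{i\phi}v$, $0\le\phi\le2\pi$.

For a reflecting hyperplane $H$, let $W_H$ be its pointwise stabilizer and $o_H=|W_H|$. Let $\sigma_H\in B$ be a counterclockwise turn through $2\pi/o_H$ around $H$. Put $R=\mathbb Z[u_{H,j}^{\pm1}]$, where $0\le j<o_H$ and $u_{H,j}$ depends only on $j$ and the orbit of $H$. The generic Hecke algebra [BMR] is

$$\mathcal H=R[B]\Big/\Big(\prod_j(\sigma_H-u_{H,j})\Big).$$

We use the **freeness theorem**: $\mathcal H$ is a free $R$-module of rank $|W|$. It is the work of many authors and was completed in [T]; see [CCPP, §2.2] for its history.

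A *canonical trace* is an $R$-linear form $t:\mathcal H\to R$ with the following properties.

* (T1) It satisfies $t(yy')=t(y'y)$, and this bilinear form is unimodular.
* (T2) At $u_{H,j}=e^{2\pi ij/o_H}$ it becomes the form $g\mapsto\delta_{g,1}$ on the group algebra.
* (T3) It satisfies $t(b^{-1})^\vee=t(b\boldsymbol\pi)/t(\boldsymbol\pi)$ for $b\in B$, where $\vee$ inverts the $u_{H,j}$.

There is at most one such form [BMM, 2.1]. For Coxeter groups it is the usual trace $T_g\mapsto\delta_{g,1}$. Now specialize

$$u_{H,j}=u_{H,j}(c):=e^{2\pi ij/o_H}\exp\Big(\frac1{o_H}\sum_{1\ne s\in W_H}c_s\det(s)^j\Big),\tag{2}$$

and call the resulting algebra $\mathcal H_c$. For small $c$ it is semisimple, and its irreducible characters $\chi_c$ deform those of $W$. The *Schur elements* $S_\chi$ are defined by

$$t=\sum_\chi\chi_c/S_\chi .$$

They are known explicitly for every $W$. Up to a constant and a monomial, each is a product of cyclotomic polynomials evaluated at monomials in roots of the parameters [GP, Ch].

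### 1.4 New results

**Theorem A.** For every finite complex reflection group $W$ and every $w\in W$,

$$I_w=\frac{1}{\varepsilon(w)|Z_w|}\sum_{\chi}\frac{\chi(w)}{S_\chi},\qquad\quad K_w(\tau)=\frac{1}{\varepsilon(w)|Z_w|\,P_w(\tau)}\sum_\chi\frac{\chi(w)\,e^{\tau D_\chi}}{S_\chi}.$$

**Theorem B.** Let $W$ be an irreducible finite Coxeter group of rank $n$, with degrees $d_1,\dots,d_n$ and Coxeter number $h$. Let $w$ be a Coxeter element, and set all $x_s=x$. Then

$$I_w=\frac{(-1)^n}{h}\,\big(2\sin(x/2)\big)^n\prod_{j=1}^n\frac{\sin((d_j-1)x/2)}{\sin(d_jx/2)}.$$

For $\mathfrak S_d$ the degrees are $2,\dots,d$, and the product telescopes to (1).

Next let $\Sigma$ be a smooth projective curve of genus $\mathsf g$, with line bundles $L_1,L_2$ of degrees $k_1,k_2$. Prescribe monodromies $w_1,\dots,w_r$ at $r$ fixed points of $\Sigma$, and allow $m$ moving branch points of types $\mathbf C$. Integrating over admissible covers of the parametrized curve $\Sigma$, define

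$$\mathcal Z=\sum_{m,\mathbf C}\frac{x^{\mathbf C}}{m!}\int\mathrm{eu}_{\hbar}\big(-R\Gamma(\mathcal V\otimes f^*L_1)\big)\ \mathrm{eu}_{-\hbar}\big(-R\Gamma(\mathcal V^*\otimes f^*L_2)\big).$$

Put $N_1=n(\mathsf g-1-k_1)+\sum_l\operatorname{age}(w_l)$ and $N_2=n(\mathsf g-1-k_2)+\sum_l\operatorname{age}(w_l^{-1})$.

**Theorem C.** For every finite complex reflection group $W$,

$$\mathcal Z=\hbar^{N_1+N_2}e^{-\pi iN_2}\sum_\chi\Big(\frac{|W|}{\chi(1)}\Big)^{2\mathsf g-2}\Big(\frac{\chi(1)S_\chi}{|W|}\Big)^{k_1+k_2}e^{-k_1D_\chi}\prod_{l=1}^r\frac{|W|\,\chi(w_l)}{|Z_{w_l}|\,\chi(1)}.$$

For $W=\mathfrak S_d$, the formulas for $I_w$ and $\mathcal Z$ recover those of [C2]. For $\mathbb Z_r\wr\mathfrak S_d$, Theorem A is an admissible-cover counterpart of [RZ]. To my knowledge the theorems are new beyond these families. The new cases include $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$, $H_4$ and all non-real exceptional groups.

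The main step is algebraic.

**Theorem D.**

(a) There are braids $b_g$ lifting the elements $g\in W$, with $b_1=1$, which form an $R$-basis of $\mathcal H$. The coefficient of $b_1$ is the canonical trace.

(b) If $0<a<1$ and $e^{2\pi ia}$ is an eigenvalue of $w\in W$, then

$$\sum_\chi\frac{\chi(w)\,e^{aD_\chi}}{S_\chi}=0 .$$

The existence of the canonical trace was conjectured in [BMM]. Its proof was recently completed by case-by-case computer calculations [CCPP]. We deduce it uniformly from the freeness theorem, and this construction is what gives (b).

**Plan.** Section 2 shows by localization that the $I_w$ satisfy equations of the shape D(b), and that these equations have a unique solution. Section 3 proves Theorem D. Section 4 deduces Theorems A, B and C.

## 2. Localization

The method of varying the linearization comes from Faber–Pandharipande and [C1]. A twist similar to our $\mathcal V(-p_0)$ appears in [RZ].

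We use two standard facts. First, on a genus zero curve with monodromies $g_l$ at the markings $p_l$, orbifold Riemann–Roch [AGV] gives

$$\operatorname{rk}\mathbb E_{p_0}(V)=\sum_{l\ne0}\operatorname{age}(g_l)-\operatorname{age}(g_0^{-1}).\tag{3}$$

On $\overline A(w,\mathbf C)$, the sheaf $\mathcal V^*\otimes f^*\mathcal O(-1)$ has no sections, and its $H^1$ has rank $\sum_{l\ge0}\operatorname{age}(g_l^{-1})$. A reflection satisfies $\operatorname{age}(s)+\operatorname{age}(s^{-1})=1$. So the bundle defining $I_w$ has rank exactly $m$.

Second, put $E=-R\Gamma(\mathcal V)$ and $E'=-R\Gamma(\mathcal V^*)$. The Mumford relation for $W$-covers [BGP] says that $c(E^\vee)\,c(E')=1$ in rational cohomology. Equivalently,

$$\mathrm{eu}_{-\tau}(E)\,\mathrm{eu}_\tau(E')=(-\tau)^{\operatorname{rk}E}\,\tau^{\operatorname{rk}E'}.\tag{4}$$

Twisting by $-p$ changes $E$ or $E'$ by the invariant part of the fibre at $p$. This bundle has finite structure group, so its rational Chern classes vanish. Hence (4) also holds for $\mathbb E_p(V)$ and $\mathbb E_{p'}(V^*)$, for any markings $p,p'$.

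Put $\Theta(w)=\varepsilon(w)|Z_w|I_w$, and extend $\Theta$ linearly to the group algebra.

**Proposition 1.** We have $\Theta(1)=1$. For every $w\in W$,

$$\Theta(we^{\tau D})=\varepsilon(w)|Z_w|\,P_w(\tau)K_w(\tau)\qquad\text{in }\mathbb C[\tau][[x]].\tag{5}$$

*Proof.* Let $w=1$. The term $m=0$ of $I_1$ is $1/|W|$. For $m>0$ the monodromy is nontrivial. Then $\mathcal V|_{p_0}/H^0(\mathcal V)$ is a nonzero subbundle of $\mathbb E_{p_0}(V)$ with finite structure group, so the Euler class vanishes. This proves $\Theta(1)=1$.

Now let $w$ be arbitrary. Let $\mathbb C^*$ act on $\mathbb P^1$ with tangent weights $1$ at $0$ and $-1$ at $\infty$. Using a second torus factor, give $\mathbb E_{p_0}(V)$ the extra weight $-\tau$. Give $\mathcal O(-1)$ the weights $\tau-1$ at $0$ and $\tau$ at $\infty$. Since the rank equals the dimension, the equivariant integrals sum to $I_w$ for all $\tau$.

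A fixed curve has the form $\mathcal C_0\cup\mathcal C_1\cup\mathcal C_\infty$. The component $\mathcal C_1$ has degree one over $\mathbb P^1$. It has some monodromy $g$ at $\infty$ and $g^{-1}$ at $0$, and its cover has automorphism group $Z_g$. The trees $\mathcal C_0$ and $\mathcal C_\infty$ are contracted, are attached at nodes $n_0$ and $n_\infty$, and may be absent.

In K-theory, the two summands of our bundle restrict to

$$H^1(\mathcal C_0,\mathcal V(-n_0))+H^1(\mathcal C_1,\mathcal V(-\infty))+H^1(\mathcal C_\infty,\mathcal V(-p_0)),$$

$$H^1(\mathcal C_0,\mathcal V^*(-n_0))+H^1(\mathcal C_1,\mathcal V^*\otimes f^*\mathcal O(-1))+H^1(\mathcal C_\infty,\mathcal V^*(-n_\infty)).$$

The first line carries the extra weight $-\tau$. The outer terms of the second line have weights $\tau-1$ and $\tau$.

Let $o$ be the order of $g$. Gluing at either node has degree $|Z_g|/o$. The normal direction that smooths the twisted node has Euler class $(\pm1-\psi)/o$. So the nodes $n_0$ and $n_\infty$ contribute $|Z_g|/(1-\psi)$ and $|Z_g|/(-1-\psi)$. Moving the point $0$ contributes the weight $1$.

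*Contribution at $0$.* The sum over all markings mapping to $0$ is $|Z_g|K_g(\tau)$. The terms $\delta_{g,1}$ and $x_{g^{-1}}$ account for the cases of no marking and one marking, when $\mathcal C_0$ is absent.

*Contribution of $\mathcal C_1$.* Decompose $V$ into eigenlines of $g$. Each summand of $\mathcal V(-\infty)$ pushes forward to $\mathcal O_{\mathbb P^1}(-1)$, so it has no cohomology. The same holds for the summands of $\mathcal V^*\otimes f^*\mathcal O(-1)$ with eigenvalue $1$.

Consider an eigenvalue $e^{2\pi ia}\neq1$ of $g$ on $V$. The corresponding summand of $\mathcal V^*\otimes f^*\mathcal O(-1)$ pushes forward to $\mathcal O_{\mathbb P^1}(-2)$, with weights $\tau-a-1$ at $0$ and $\tau-a+1$ at $\infty$. Its $H^1$ is a line of weight $\tau-a$. Including automorphisms, $\mathcal C_1$ contributes $P_g(\tau)/|Z_g|$.

*Contribution at $\infty$.* Suppose $\mathcal C_\infty$ carries $k\ge1$ reflections $s_1,\dots,s_k$. Its other monodromies are $w$ and $g^{-1}$. By (3), the bundle $H^1(\mathcal C_\infty,\mathcal V^*(-n_\infty))$ has rank

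$$\ell=\sum_{l=1}^k\operatorname{age}(s_l^{-1})+\operatorname{age}(w^{-1})-\operatorname{age}(g^{-1}),$$

and $H^1(\mathcal C_\infty,\mathcal V(-p_0))$ has rank $k-\ell$. By (4), the product of their Euler classes is $(-1)^{k-\ell}\tau^k$. Also $\int_{\overline M_{0,k+2}}(-1-\psi)^{-1}=(-1)^k$. Each cover therefore has weight

$$e^{-\pi i\ell}\,\tau^k\prod_l x_{s_l}=\frac{\varepsilon(g)}{\varepsilon(w)}\,(-\tau)^k\prod_l c_{s_l}.$$

The degree of the space of covers over $\overline M_{0,k+2}$ is $|Z_w|^{-1}$ times the number of tuples $(s_l)$, in the given classes, such that $ws_1\cdots s_k$ is conjugate to $g$. The total contribution at $\infty$ is thus

$$\frac{\varepsilon(g)|Z_g|}{\varepsilon(w)|Z_w|}\sum_{k\ge0}\frac{(-\tau)^k}{k!}\sum_{ws_1\cdots s_k\sim g}c_{s_1}\cdots c_{s_k}.$$

The term $k=0$ accounts for the case when $\mathcal C_\infty$ is absent.

Multiply the three contributions and sum over the classes $[g]$. The result is $\Theta(w)=\Xi(we^{-\tau D})$, where $\Xi$ is the linear extension of $g\mapsto\varepsilon(g)|Z_g|P_g(\tau)K_g(\tau)$. By linearity we may replace $w$ by $we^{\tau D}$, which gives (5). ∎

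In particular, $\Theta(we^{aD})=0$ whenever $a=a_j(w)\ne0$. These equations determine $\Theta$.

**Lemma 2.** Choose a number $a(w)$ for each $w\ne1$. There is at most one $\mathbb C[[x]]$-linear form $\theta$ on $\mathbb C[[x]]W$ such that $\theta(1)=1$ and $\theta(we^{a(w)D})=0$ for all $w\neq1$.

*Proof.* Let $\delta$ be the difference of two solutions. Suppose that its values lie in the ideal $(x)^k$. For $w\neq1$ we get $\delta(w)\equiv\delta(we^{a(w)D})=0$ modulo $(x)^{k+1}$. Also $\delta(1)=0$. By induction on $k$, $\delta=0$. ∎

## 3. Proof of Theorem D

In this section the $c_s$ are arbitrary complex numbers, constant on conjugacy classes.

### 3.1 A flat connection

We use a two-sided form of the Dunkl–KZ system with spectral parameter; compare [O].

Take $\langle\ ,\ \rangle$ to be linear in the first variable. Let $X=V^{\rm reg}\times V^{\rm reg}$, with points $(\xi,\eta)$, and give the second factor the conjugate complex structure. The functions

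$$\lambda_g=-\langle\xi,g\eta\rangle\qquad(g\in W)$$

are holomorphic. Let $\Lambda$ be the diagonal operator $g\mapsto\lambda_g\,g$ on $\mathbb CW$.

Let $r_s$ be a nonzero vector normal to the hyperplane of $s$. Write $\mathsf L_s$ and $\mathsf R_s$ for left and right multiplication by $s$. On the trivial bundle with fibre $\mathbb CW$, put

$$\nabla=d+A+A'-d\Lambda,$$

$$A=\frac1{2\pi i}\sum_sc_s\,d\log\langle\xi,r_s\rangle\,\mathsf L_s,\qquad A'=\frac1{2\pi i}\sum_sc_s\,d\log\langle r_s,\eta\rangle\,\mathsf R_s.$$

This connection is invariant under the action $(\xi,\eta,g)\mapsto(g_1\xi,\,g_2\eta,\,g_1gg_2^{-1})$ of $W\times W$. For a section $\Phi$, we write $g\Phi$ for its translate by $(g,1)$.

The function $\lambda_{sg}-\lambda_g$ is a nonzero constant times $\langle\xi,r_s\rangle\langle r_{g^{-1}sg},\eta\rangle$. Hence $A+A'$ has zero diagonal, and its other entries are

$$(A+A')_{hg}=\frac{D_{hg}}{2\pi i}\,d\log(\lambda_h-\lambda_g).\tag{6}$$

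Here $(D_{hg})$ is the matrix of multiplication by $D$.

The KZ connections $d+A$ and $d+A'$ are flat [BMR, §4], and their coefficients commute with each other. By (6), $(A+A')\wedge d\Lambda+d\Lambda\wedge(A+A')=0$. So $\nabla$ is flat.

For a path $\gamma$ from $v$ to $gv$, let $T_\gamma$ be parallel transport along $(\gamma,v)$. Then $\beta(\gamma)=T_\gamma^{-1}\mathsf L_g$ is a representation of $B$ on $\mathbb CW$. The same construction for $d+A$ gives the usual KZ homomorphism $\rho:B\to(\mathbb CW)^\times$.

Both $\beta$ and $\rho$ factor through $\mathcal H_c$. To see this, restrict to a small $W_H$-stable disc transverse to $H$. The connection has a simple pole there, with residue $D_H/2\pi i$, where $D_H=\sum_{1\neq s\in W_H}c_ss$. For small $c$, a unique holomorphic gauge transformation equal to $1$ at the centre removes the regular part. By uniqueness it is $W_H$-equivariant.

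The image of $\sigma_H$ is therefore conjugate to $e^{D_H/o_H}s_H$, where $s_H\in W_H$ has determinant $e^{2\pi i/o_H}$. This operator is diagonalizable with the eigenvalues (2). So the Hecke relation holds for small $c$. By analytic continuation it holds for all $c$.

### 3.2 Normalized sections

Let $X^\circ\subset V\times V$ be the set where the $\lambda_g$ are pairwise distinct. It is contained in $X$ and is the complement of a complex hypersurface. It is stable under $W\times W$ and under scaling of $\xi$. It contains $(v,v)$ for generic $v$.

For $p=(\xi,\eta)\in X^\circ$, write $zp=(z\xi,\eta)$. Call a flat germ $\Phi$ at $p$ **$g$-normalized** if its continuation along this ray satisfies

$$e^{-z\lambda_g(p)}\Phi(zp)\to g\qquad(z\to+\infty).$$

Call a flat germ $\Psi$ of the dual bundle $g$-normalized if $e^{z\lambda_g(p)}\Psi(zp)$ tends to the dual basis vector $g^*$.

**Lemma 3.** Every point of $X^\circ$ has a neighbourhood with a flat frame $(Y_g)_{g\in W}$ such that $Y_g$ is $g$-normalized at each point of the neighbourhood. The dual frame has the same property.

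*Proof.* Along the ray, the flatness equation is

$$\partial_zY=\Big(\Lambda(p)-\frac{D}{2\pi iz}\Big)Y.$$

The matrix $\Lambda(p)$ has distinct eigenvalues, and $D$ has zero diagonal. We apply the classical asymptotic existence theorem with parameters ([S]; [JMU, §§2–3]). For $p$ near the given point, it provides a fundamental solution $Y=Ge^{z\Lambda}$, holomorphic in $p$, with

$$G=1+G_1(p)/z+O(z^{-2}).$$

This expansion is uniform in $p$, on a sector of opening greater than $\pi$ that contains the positive real axis.

The equation gives $(G_1)_{hg}=D_{hg}/\big(2\pi i(\lambda_h-\lambda_g)\big)$ for $h\ne g$. By (6), $A+A'+[G_1,d\Lambda]=0$.

The pullback of $\nabla$ under $(z,p)\mapsto zp$ is flat. Hence $d_pY+(A+A'-z\,d\Lambda)Y=YQ$, where $Q$ is a matrix of one-forms independent of $z$. Then

$$e^{z\Lambda}Qe^{-z\Lambda}=G^{-1}\big(d_pG+(A+A')G+z[G,d\Lambda]\big)=O(1/z).$$

So the diagonal of $Q$ vanishes. For $h\ne g$, the function $e^{z(\lambda_h-\lambda_g)}$ grows along some ray of the sector, so $Q_{hg}=0$ as well. Thus $Y$ is flat in all directions. Take the columns of $Y$ and the rows of $Y^{-1}$ at $z=1$. ∎

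**Lemma 4.** Let $p\in X^\circ$.

1. If $\Phi_g$ is $g$-normalized at $p$ for each $g$, then the $\Phi_g$ form a basis.
2. Suppose that $\operatorname{Re}\lambda_g(p)<\operatorname{Re}\lambda_h(p)$ for all $h\ne g$. Then there is exactly one $g$-normalized germ at $p$. With $\eta$ fixed, it stays $g$-normalized when $\xi$ moves along a straight segment within $X^\circ$. The same holds when $\xi$ is rotated to $e^{i\phi}\xi$ with $|\phi|\le\pi$.
3. Statements 1 and 2 hold for the dual bundle, with $-\lambda$ in place of $\lambda$.
4. Let $\Phi$ be $g$-normalized at $p$, and let the dual germ $\Psi$ be $h$-normalized at $p$. Then $\Psi(\Phi)=1$ if $g=h$, and $\Psi(\Phi)=0$ if $\operatorname{Re}\lambda_g(p)<\operatorname{Re}\lambda_h(p)$.

*Proof.* In a frame from Lemma 3, the section $\sum\alpha_hY_h$ is $g$-normalized at a point exactly when

* $\alpha_g=1$, and
* $\alpha_h=0$ for every $h\neq g$ with $\operatorname{Re}\lambda_h\ge\operatorname{Re}\lambda_g$ at that point.

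This proves statement 1, and existence and uniqueness in statement 2.

Along either kind of path in statement 2, the function $\operatorname{Re}(\lambda_h-\lambda_g)$ starts positive. It is either affine, or a sinusoid on at most half a period. So once it is negative, it stays negative. Cover the path by finitely many frames. In each frame the coefficients are constant, and the conditions above can only become weaker as we advance. This proves statement 2.

Statement 3 is proved in the same way. For statement 4, the constant $\Psi(\Phi)$ equals $e^{z(\lambda_g-\lambda_h)}(\delta_{gh}+o(1))$ as $z\to+\infty$. ∎

### 3.3 The trace

Let $\Omega\subset X$ be the open set where $\operatorname{Re}\lambda_1<\operatorname{Re}\lambda_g$ for all $g\ne1$. By the Cauchy–Schwarz inequality, $\Omega$ contains the whole diagonal $\{(v,v):v\in V^{\rm reg}\}$.

By Lemmas 3 and 4, the unique $1$-normalized germs form a single-valued flat section $\Phi$ on $\Omega\cap X^\circ$. It extends to $\Omega$, because a complex hypersurface does not disconnect a ball. Likewise, the $1$-normalized dual germs form a flat section $\Psi$ on $\{(-\xi,\eta):(\xi,\eta)\in\Omega\}$. By uniqueness, both sections are invariant under the diagonal action of $W$.

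Let $\Phi_v$ be the germ of $\Phi$ at $(v,v)$. Let $\Psi_v$ be the continuation of $\Psi$ along $(e^{i\phi}v,v)$, as $\phi$ decreases from $\pi$ to $0$. For a path $\gamma$ from $v$ to $gv$, put

$$t_c(\gamma)=\Psi_v\big(\beta(\gamma)\Phi_v\big).$$

In other words, we continue $\Psi_v$ along $(\gamma,v)$ and pair it with $g\Phi$ at $(gv,v)$.

The sections $\Phi_v$ and $\Psi_v$ are flat as $v$ varies. Since $\nabla$ is flat, $t_c(\gamma)$ is unchanged when $\gamma$ and its base point are deformed together. It is also unchanged when $\gamma$ is translated by $W$. So it depends only on the free homotopy class of $\gamma$ in $V^{\rm reg}/W$.

Thus $t_c$ is a class function on $B$. It is also a matrix coefficient of $\beta$. Hence **$t_c$ is a trace on $\mathcal H_c$**.

### 3.4 A basis of straight paths

Fix $v$ with $(v,v)\in X^\circ$. Fix a ball $O$ around $v$ with $O\times\{v\}\subset\Omega\cap X^\circ$. Choose a small $\phi_0>0$, and a generic point $v'\in O$ very close to $e^{i\phi_0}v$.

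The segments $[-v,gv']\times\{v\}$ then lie in $X^\circ$. Indeed, they need only avoid finitely many complex hyperplanes, none of which contains $-v$.

Define $b_g$ as the following path. First rotate $v$ counterclockwise to $-v$. Then go straight to $gv'$, and then straight to $gv$. These braids do not depend on $c$. We have $b_1=1$, because this path is a small perturbation of a loop in $\mathbb C^*v$ with winding number zero.

**Proposition 5.** For every $c$, the $b_g$ form a basis of $\mathcal H_c$, and the form $t_c(yy')$ is nondegenerate. Moreover,

$$t_c(b_g)=t_c(\boldsymbol\pi b_g^{-1})=\delta_{g,1}.$$

*Proof.* At $(gv',v)$ the section $g\Phi$ is $g$-normalized, and $\operatorname{Re}\lambda_g$ is strictly smallest. By Lemma 4, its straight continuation $\Phi_g$ to $(-v,v)$ is $g$-normalized. So the $\Phi_g$ form a basis.

Rotating back to $(v,v)$ turns $\Phi_g$ into $\beta(b_g)\Phi_v$. Since $\dim\mathcal H_c=|W|$, the $b_g$ form a basis of $\mathcal H_c$, and the map $y\mapsto\beta(y)\Phi_v$ is injective. At $(-v,v)$, $\operatorname{Re}\lambda_1$ is strictly largest. Hence $t_c(b_g)=\Psi(\Phi_g)=\delta_{g,1}$.

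Scalar rotations commute with paths up to homotopy. So $b_g\boldsymbol\pi^{-1}$ is represented by the straight segments $v\to-gv'\to-gv$, followed by the clockwise rotation from $-gv$ to $gv$. The covector

$$\Psi_g:=\Psi_v\circ\beta(\boldsymbol\pi b_g^{-1})$$

is the continuation of $g\Psi_v$ backwards along this path.

The backward rotation turns $g\Psi_v$ into $g\Psi$. At $(-gv',v)$ this section is $g$-normalized, and $\operatorname{Re}\lambda_g$ is strictly largest. By Lemma 4, $\Psi_g$ is $g$-normalized at $(v,v)$. Hence the $\Psi_g$ form a basis of the dual space. At $(v,v)$, $\operatorname{Re}\lambda_1$ is strictly smallest, so $t_c(\boldsymbol\pi b_g^{-1})=\Psi_g(\Phi_v)=\delta_{g,1}$.

Finally, suppose that $t_c(y'y)=0$ for all $y'$. Then every $\Psi_g$ kills $\beta(y)\Phi_v$, so $y=0$. ∎

**Proof of Theorem D(a).** By Fourier inversion on $W_H$, every complex specialization of $R$ has the form $u_{H,j}=\mu_H\,u_{H,j}(c)$, with $\mu_H\in\mathbb C^*$ constant on orbits. There is a character $\mu$ of $B$ with $\mu(\sigma_H)=\mu_H$ [BMR, §2]. The map $b\mapsto\mu(b)b$ identifies the specialized algebra with $\mathcal H_c$.

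Proposition 5 therefore gives three facts at every complex specialization:

* the $b_g$ form a basis;
* the coefficient of $b_1$ is a nondegenerate trace;
* this trace vanishes on $\boldsymbol\pi b_g^{-1}$ exactly when $g\ne1$.

Consider the determinant of the $b_g$ with respect to an $R$-basis of $\mathcal H$. It is a nowhere vanishing Laurent polynomial, so it is an integer times a monomial. At $u_{H,j}=e^{2\pi ij/o_H}$, the $b_g$ become the basis $W$ of the group ring over a ring of cyclotomic integers. So the integer is a unit, hence $\pm1$. Thus the $b_g$ form an $R$-basis.

Let $t$ be the coefficient of $b_1$. It is a trace, it satisfies (T2), and it specializes to $t_c$. Its Gram determinant vanishes nowhere and equals $\pm1$ at the group specialization. So it is a unit, which proves (T1).

For (T3) we argue as in [MM]. The rule $\iota(rb)=r^\vee b^{-1}$ defines a semilinear anti-automorphism of $\mathcal H$. So the $b_g^{-1}$ also form a basis. The two $R$-linear forms

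$$y\mapsto t(\boldsymbol\pi)\,t(\iota y)^\vee\qquad\text{and}\qquad y\mapsto t(y\boldsymbol\pi)$$

agree on this basis, and $t(\boldsymbol\pi)\ne0$. This proves (T3). ∎

### 3.5 Proof of Theorem D(b)

Let $c$ be small. Then $\rho:\mathcal H_c\to\mathbb CW$ is an isomorphism, because $\rho(b_g)=g$ at $c=0$. Put

$$\theta=t_c\circ\rho^{-1}=\sum_\chi\chi/S_\chi .$$

This form is holomorphic in $c$. The equality $t_c(\gamma)=\theta(\rho(\gamma))$ holds for every base point, since both sides depend only on the free homotopy class of $\gamma$. We must show that $\theta(e^{aD}w)=0$.

Put $\zeta=e^{2\pi ia}$. Let $v_0$ be a unit vector with $wv_0=\zeta v_0$, and let $W_0$ be its stabilizer. Choose $v_1$ with $(v_1,v_1)\in X^\circ$, and put $v=v_0+\epsilon v_1$. Then $(v,v)\in X^\circ$ for all small $\epsilon>0$.

For each $k\in W_0$, fix a smooth path $\delta_k$ in $V^{\rm reg}$ from $\zeta v_1$ to $kwv_1$. Let $\gamma_{k,\epsilon}$ be the rotation $e^{i\phi}v$, $0\le\phi\le2\pi a$, followed by the short path $\zeta v_0+\epsilon\delta_k$. For small $\epsilon$, this path lies in $V^{\rm reg}$ and ends at $kwv$.

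*Step 1: $t_c(\gamma_{k,\epsilon})=0$ for small $\epsilon$.* We compute the pairing at the point $(z\zeta v,v)$, and let $z\to+\infty$.

The continuation of $\Psi_v$ to $(\zeta v,v)$ is obtained from $\Psi$ at $(-v,v)$ by a rotation through the angle $2\pi a-\pi$. By Lemma 4 it is $1$-normalized. So at $(z\zeta v,v)$ it is

$$O\big(e^{z|v|^2\cos2\pi a}\big).$$

The section $kw\Phi$ is $O(e^{-z|v|^2})$ at $(z\,kwv,v)$. Transport it backwards along the short path scaled by $z$. On that path $A'=0$, the form $A$ is independent of $z$, and $\int\|d\Lambda\|\le C\epsilon z$ with $C$ independent of $\epsilon$ and $z$. By Gronwall's inequality, for fixed $\epsilon$ the transported section at $(z\zeta v,v)$ is

$$O\big(e^{-z|v|^2+C\epsilon z}\big).$$

Since $\cos2\pi a<1$, the product of the two bounds tends to zero when $\epsilon$ is small. The pairing does not depend on $z$, so it is zero.

*Step 2: the limit $\epsilon\to0$.* Transport for $d+A$ along the rotation is $e^{-aD}$. So

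$$\rho(\gamma_{k,\epsilon})=e^{aD}\,T_{k,\epsilon}^{-1}\,kw,$$

where $T_{k,\epsilon}$ is transport for $d+A$ along the short path.

On the short path, the terms of $A$ with $s\in W_0$ do not depend on $\epsilon$, and the other terms are $O(\epsilon)$. Hence $T_{k,\epsilon}$ converges to an element $T_k\in\mathbb CW_0$ with $T_k=1+O(c)$. Step 1 now gives

$$\theta\big(e^{aD}\,T_k^{-1}k\,w\big)=0\qquad(k\in W_0).$$

For small $c$, the elements $T_k^{-1}k$ form a basis of $\mathbb CW_0$. Some linear combination of them equals $1$. Hence $\theta(e^{aD}w)=0$. ∎

## 4. Proofs of Theorems A, B and C

### Proof of Theorem A

Expand $\theta=\sum\chi/S_\chi$ as a power series in $x$. We have $\theta(1)=t(1)=1$. By Theorem D(b) and Proposition 1, the forms $\theta$ and $\Theta$ both satisfy the equations of Lemma 2, with $a(w)$ any nonzero $a_j(w)$. So $\Theta=\theta$. This is the formula for $I_w$. The formula for $K_w$ then follows from (5). ∎

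### Proof of Theorem B

We use roots of the full twist, following Broué–Michel [BMi] and Douvropoulos [D].

Put $q=e^{ix}$ and $N=|\mathcal R|=nh/2$. Here $c_s=ix$, so the elements $q^{1/2}\sigma_H$ satisfy $(T-q)(T+1)=0$. We use the following standard facts [GP, Sp].

* Each $S_\chi$ lies in $\mathbb C[q^{\pm1}]$, and $S_{\rm triv}=\prod_j(q^{d_j}-1)/(q-1)$.
* If a braid $b$ has exponent sum $l$, then $q^{l/2}t(b)\in\mathbb Z[q^{\pm1}]$. The exponent sum of $\boldsymbol\pi$ is $2N$.
* The Coxeter element $w$ has $a_j(w)=(d_j-1)/h$ and $|Z_w|=h$. It has an eigenvector in $V^{\rm reg}$ with eigenvalue $e^{2\pi i/h}$.

Write $D_\chi=ix\kappa_\chi$, where $\kappa_\chi=\sum_s\chi(s)/\chi(1)$. This number is a rational algebraic integer, hence an integer. It lies in $[-N,N]$, and it equals $N$ only for the trivial character. Put

$$F(\tau)=\theta(we^{\tau D})=\sum_{\kappa=-N}^{N}F_\kappa\,q^{\kappa\tau},\qquad F_\kappa=\sum_{\kappa_\chi=\kappa}\frac{\chi(w)}{S_\chi}\in\mathbb C(q).$$

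Rotating the regular eigenvector through $2\pi/h$ gives a braid $b$ with $b^h=\boldsymbol\pi$ and $\rho(b)=we^{D/h}$. Its exponent sum is $n$. For every integer $k$,

$$\sum_\kappa F_\kappa\,q^{(N+\kappa)/h}\,q^{k(N+\kappa)}=q^{n/2+Nk}\,t(b\boldsymbol\pi^k)\in\mathbb C(q).$$

Inverting a Vandermonde matrix gives $F_\kappa q^{(N+\kappa)/h}\in\mathbb C(q)$. So $F_\kappa=0$ unless $h$ divides $N+\kappa$.

Therefore $q^{N\tau}F(\tau)$ is a polynomial of degree $n$ in $q^{h\tau}$, with leading coefficient $1/S_{\rm triv}$. By (5), $F$ is divisible by $P_w(\tau)$. So the roots of this polynomial are the $q^{d_j-1}$, counted with multiplicity. Hence

$$F(\tau)=q^{-N\tau}\prod_{j}\frac{(q-1)(q^{h\tau}-q^{d_j-1})}{q^{d_j}-1}=\prod_j\frac{2i\sin(x/2)\,\sin\big((h\tau-d_j+1)x/2\big)}{\sin(d_jx/2)}.\tag{7}$$

Since $\varepsilon(w)=i^n$, Theorem A gives $I_w=F(0)/(i^nh)$. This is the stated product. ∎

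Formula (7) also evaluates $K_w(\tau)$ as a product. If we replace $x$ by $x/\tau$ and let $\tau\to\infty$, it becomes the Chapuy–Stump formula [CS] for reflection factorizations of a Coxeter element.

### Proof of Theorem C

We follow the gluing argument of [BP, C2]. Put $\widetilde{\mathcal Z}=\hbar^{-N_1-N_2}e^{\pi iN_2}\mathcal Z$.

Degenerate $\Sigma$, with its line bundles and fixed points, to two curves meeting at one node. The degeneration formula [AF] for $\Sigma\times BW$ sums over the monodromy class $[w]$ at the node, with weight $|Z_w|$. The normalization sequence contributes the further factor $(-\hbar^2)^{\dim V^w}$. Each $N_i$ is the sum of its values on the two pieces, plus $\dim V^w$. Hence

$$\widetilde{\mathcal Z}=\sum_{[w]}|Z_w|\ \widetilde{\mathcal Z}'(\dots,w)\ \widetilde{\mathcal Z}''(w^{-1},\dots).\tag{8}$$

*Degrees $(0,0)$.* Deform $L_1$ and $L_2$ to trivial bundles. By (4) the integrand is constant, so only $m=0$ contributes. Then $\widetilde{\mathcal Z}$ is the weighted number of $W$-covers, and the theorem is Frobenius' formula.

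*Caps.* Call $\mathbb P^1$ with one fixed point a cap. Its series is a class function of the monodromy $w$, so it can be written uniquely as

$$\widetilde{\mathcal Z}(w)=\frac1{|Z_w|}\sum_\chi\frac{\chi(1)\chi(w)}{|W|}\,\nu_\chi.$$

By (8) and orthogonality of characters, attaching this cap at an extra fixed point multiplies the $\chi$-term of the formula by $\nu_\chi$. So $\nu_\chi$ is multiplicative in $(k_1,k_2)\in\mathbb Z^2$. It suffices to compute it in degrees $(0,-1)$ and $(-1,0)$.

*Degrees $(0,-1)$.* The class $-R\Gamma(\mathcal V)$ is $\mathbb E_{p_0}(V)$ minus a bundle of rank $\dim V^w$ with finite structure group. So $\mathcal Z=\hbar^{-\dim V^w}I_w$, and $\widetilde{\mathcal Z}=\theta(w)/|Z_w|$. This gives

$$\nu_\chi=\frac{|W|}{\chi(1)S_\chi}.$$

*Degrees $(-1,0)$.* Let $I^*_w$ be the series $I_w$ for the representation $V^*$. Then $\mathcal Z=(-\hbar)^{-\dim V^w}I^*_w$. So $\widetilde{\mathcal Z}=\theta^*(w)/|Z_w|$, where

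$$\theta^*(w)=e^{-\pi i\operatorname{age}(w)}|Z_w|I_w^*.$$

Apply Proposition 1 to $V^*$ and take complex conjugates of all coefficients. The integrals are rational numbers, so they do not change. The element $D$ attached to $V^*$ becomes $-D$. We obtain $\theta^*(1)=1$, and $\theta^*(we^{(a-1)D})=0$ whenever $a=a_j(w)\neq0$.

The form $y\mapsto\theta(ye^D)$ satisfies the same equations. This follows from Theorem D(b), together with $\theta(e^D)=t_c(\boldsymbol\pi)=1$ from Proposition 5. By Lemma 2 the two forms are equal. This gives

$$\nu_\chi=\frac{|W|\,e^{D_\chi}}{\chi(1)S_\chi}.$$

These two values yield the stated formula. ∎
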